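\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cE{\mathcal{E}}
\newcommand\fb{\mathfrak{b}}
\newcommand\eps{\varepsilon}
\newcommand\loc{\mathrm{loc}}
\newcommand\norm[1]{\lVert #1\rVert}
\DeclareMathOperator\dvg{div}
\DeclareMathOperator\Real{Re}

\begin{document}

\title[Non-uniqueness with density-dependent viscosity]{Non-uniqueness of
finite-energy solutions for incompressible fluids with density-dependent viscosity}
\author{Claude}
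\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Navier--Stokes system for an incompressible fluid with
density-dependent viscosity in dimension $d\in\{2,3\}$. The uniqueness of its
finite-energy weak solutions is a question of P.-L.~Lions, open even in the plane.
We answer it in the negative for forced flows. For every non-constant $C^1$
viscosity law and every $q<d$, we construct a force, arbitrarily small in
$C_tL^q_x$, and a H\"older continuous density, arbitrarily close to a constant, from
which a fluid at rest has a continuum of evolutions satisfying the energy
inequality. One of them has a $C^{1+\alpha}$ velocity. For a homogeneous fluid,
such forces give a unique solution in both dimensions. The proof exploits the
variable viscosity, which relays a
displacement through an infinite family of thin layers. The unforced problem
remains open.
\end{abstract}

\maketitle
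\tableofcontents

\section{Introduction}

We consider an incompressible viscous fluid of variable density in the unit ball
$B\subset\R^d$, $d\in\{2,3\}$:
\begin{equation}\label{INS}
\begin{cases}
\partial_t\rho+\dvg(\rho u)=0,\\
\partial_t(\rho u)+\dvg(\rho u\otimes u)+\nabla p=\dvg\big(2\mu(\rho)\D u\big)+f,\\
\dvg u=0,\qquad u_{|\partial B}=0.
\end{cases}
\end{equation}
The unknowns are the density $\rho$, the velocity $u$ and the pressure $p$. The
tensor $\D u$ is the symmetric part of $\nabla u$. The viscosity law $\mu$ and the
force $f$ are given.

Global weak solutions of finite energy exist for large data, and Lions
\cite{Lions} pointed out that their uniqueness is unknown even when $d=2$. For a
homogeneous fluid, planar weak solutions are unique for every force in
$L^2_tH^{-1}_x$ \cite{LionsProdi}. Our purpose is to show that this classical
theorem fails as soon as the viscosity depends on the density. We state the
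results in Section~\ref{sec:main} and relate them to the literature in
Section~\ref{sec:review}.

\subsection{Main results}\label{sec:main}

\paragraph{\textbf{Assumptions on the viscosity law}}
We fix $\rho_*>0$ and assume that $\mu$ is of class $C^1$ near $\rho_*$, with
\begin{equation}\label{mu}
\mu_*:=\mu(\rho_*)>0,\qquad \mu_*':=\mu'(\rho_*)\neq0.
\end{equation}
Every positive non-constant $C^1$ law has such a point. All the densities below
take their values in a small neighbourhood of $\rho_*$.

\paragraph{\textbf{Weak solutions}}
Let $H$ and $V$ be the closures in $L^2(B)$ and $H^1_0(B)$ of the smooth, compactly
supported, divergence-free fields.

\begin{definition}\label{def:weak}
Let $f\in L^2((T_0,T_1),H^{-1}(B))$. A \emph{weak solution} of \eqref{INS} on
$[T_0,T_1]$ is a pair
\[
\rho\in C([T_0,T_1],L^1(B)),\qquad u\in C_{\mathrm{weak}}([T_0,T_1],H)\cap L^2((T_0,T_1),V),
\]
with $\rho$ bounded above and away from zero, which satisfies the mass equation in
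distributions, the momentum equation against divergence-free test fields, and, for
all $t\in[T_0,T_1]$,
\begin{equation}\label{energy}
\frac12\int_B\rho|u|^2(t)+\int_{T_0}^t\!\int_B2\mu(\rho)|\D u|^2
\leqslant\frac12\int_B\rho|u|^2(T_0)+\int_{T_0}^t\langle f,u\rangle .
\end{equation}
\end{definition}

By \emph{rotations} we mean rotations about the origin if $d=2$, and about the
$x_3$-axis if $d=3$. The main result is the following.

\begin{theorem}\label{th1}
Assume \eqref{mu}, and let $q\in[3/2,d)$. There exists $\alpha>0$ with the following
property. For every $\epsilon>0$ there are a rotation-invariant density
$\rho_0\in C^\alpha(\overline B)$ and a rotation-equivariant force
$f\in C([0,1],L^q(B))$, with
\[
\norm{\rho_0-\rho_*}_{C^\alpha}+\sup_{t\in[0,1]}\norm{f(t)}_{L^q}\leqslant\epsilon,
\]
for which \eqref{INS}, with initial data $(\rho,u)_{|t=0}=(\rho_0,0)$, has on $[0,1]$
\begin{itemize}
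\item a rotationally symmetric weak solution $(\rho_0,\bar u)$, with
$\bar u\in C([0,1],C^{1+\alpha}(\overline B))$;
\item a continuum of other weak solutions, none of which is rotationally
symmetric on any interval $(0,t)$.
\end{itemize}
\end{theorem}

The proof is completed in Section~\ref{sec:proof}. It rests on the estimates
stated in Section~\ref{sec:statements} and proved in Section~\ref{sec:proofs}.

The book \cite{Lions} writes the force as $\rho F$ with $F\in L^2_{t,x}$, in a
bounded domain, in $\R^d$ or on the torus. In that formulation uniqueness fails for
a much more elementary reason, which has nothing to do with the viscosity. We record
this for completeness; the proof is in Appendix~\ref{app:mass}.

\begin{theorem}\label{th2}
Consider \eqref{INS} on the torus $\mathbb T^d$, with $f=\rho F$ and any positive
continuous viscosity law. Let $a_1,a_2>0$ satisfy $a_1+a_2<1$. There are
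$\rho_0\in C^{a_1}$, arbitrarily close to $\rho_*$, and an arbitrarily small
time-independent $F\in C^{a_2}$, such that the data $(\rho_0,0)$ give rise to a
continuum of weak solutions satisfying the energy equality.
\end{theorem}

\begin{remark}\label{rem:scope}
Let us delimit the scope of Theorem~\ref{th1}.
\begin{itemize}
\item If $d=2$, then $L^q\subset H^{-1}$, so $f$ lies in the uniqueness class of
\cite{LionsProdi}. If $d=3$, one may take $q=2$. A homogeneous fluid started from
rest by a force that is small in $L^2_{t,x}$ has a unique Leray--Hopf solution
\cite{Sohr}.
\item The dependence of $\mu$ on $\rho$ causes the phenomenon. If $\mu$ is replaced
by a constant, and $f$ by the force which then produces $(\rho_0,\bar u)$, this
solution is unique. We prove this in Section~\ref{sec:constant}.
\item If $\mu$ is smooth, then $f$ is smooth except at the point $(t,x)=(0,0)$.
\item We do \emph{not} treat $f=0$, nor forces in $L^q$ with $q\geqslant d$ that
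are not multiplied by the density. These cases remain open. The exponent $q=d$ is
the scaling limit of our construction.
\end{itemize}
\end{remark}

\begin{remark}
Our mechanism can be compared with the representation of the velocity gradient used by Zodji
\cite{Zodji} for two compressible fluids. For an incompressible flow in $\R^d$, with
$\dot u=\partial_tu+u\cdot\nabla u$ and $\mathbb P$ the Leray projector, it reads
\begin{equation}\label{comm}
\mu(\rho)\nabla u=-\nabla(-\Delta)^{-1}\mathbb P(\rho\dot u-f)
+\big[\mathcal K,\mu(\rho)-\mu_*\big](2\D u),\qquad
\mathcal K=\nabla(-\Delta)^{-1}\dvg\mathbb P .
\end{equation}
The variable viscosity acts nonlocally only through the commutator. In \cite{Zodji}
this term is absorbed when the viscosity is piecewise H\"older continuous with a
small jump. Our viscosity has no jump, and its fluctuation is small in $C^\alpha$.
The commutator is therefore small, and the Stokes operator has constant coefficients
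to leading order. However, its \emph{variation} under a displacement $\eta$ of the
fluid contains the term $-\mathcal K\big((\eta\cdot\nabla\mu(\rho))\,2\D u\big)$,
which need not be small. A term of this form arises in our construction as follows.
\begin{itemize}
\item We put a weak, rapidly oscillating density on thin layers of size
$\lambda^{-j}$. During the time interval $[2^{-j},2^{1-j}]$, we shear the $j$-th
layer along itself, in phase with $\nabla\rho$. This leaves the density unchanged.
\item If the layer has been displaced, the two oscillations combine into a
non-oscillating stress proportional to the displacement. The Stokes flow generated by
this stress displaces the next, larger, layer.
\item A layer could destroy or amplify its own displacement before passing it on.
This does not happen: the relevant operator is skew-adjoint, and its kernel vanishes
on a circle ($d=2$) or on a plane ($d=3$). Hence the gain from one layer to the next
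can be prescribed.
\item Infinitely many steps take a finite time, so a perturbation emerges from
nothing. In units of the layer, the cost of each step is controlled by $\nabla^2 u$.
This leads to the condition $q<d$.
\end{itemize}
All estimates on the non-symmetric solution are made at the level of weak solutions.
No spectral analysis is needed.
\end{remark}

\subsection{Review of known results}\label{sec:review}

The theory of weak solutions for inhomogeneous incompressible fluids is due to
Kazhikhov (see \cite{AKM}), Simon \cite{Simon} and, for general viscosity laws,
Lions \cite{Lions}. When the viscosity is constant and there is no force, uniqueness
in the plane is now well understood for merely bounded densities. We refer to Danchin
and Mucha \cite{DM}, to Hao, Shao, Wei and Zhang \cite{HSWZ} and, for bounded domains,
to Wang \cite{Wang}.

Much less is known when the viscosity depends on the density. Desjardins
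\cite{Desjardins} obtained additional regularity in the plane for nearly constant
viscosity; see \cite{PengWang} for a recent extension. Uniqueness has been proved in
classes of solutions with a Lipschitz velocity, by Abidi and Zhang \cite{AZ}, Paicu
and Zhang \cite{PZ}, Gancedo and Garc\'ia-Ju\'arez \cite{GG}, and Liao and Zimmermann
\cite{LZ}. Small strong solutions in three dimensions are treated by He, Li and L\"u
\cite{HLL}, and compressible two-phase flows by Zodji \cite{Zodji}. Theorem~\ref{th1}
shows that a H\"older density and a $C^{1+\alpha}$ velocity do not by themselves
ensure uniqueness among weak solutions. The uniqueness of planar weak solutions is
still listed as a major open problem in \cite{AGZ}, and we know of no earlier
counterexample.

The closest negative results concern homogeneous fluids. Vishik \cite{Vishik} proved
non-uniqueness for the forced planar Euler equations. Albritton, Bru\'e and Colombo
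\cite{ABC} constructed two Leray solutions of the three-dimensional Navier--Stokes
equations with the same force. Their force belongs to $L^1_tL^2_x$ and has large
critical size. In the plane, their method requires a dissipation weaker than the
Laplacian \cite{AC}. A computer-assisted proof for the unforced three-dimensional
equations is given in \cite{HWY}. We borrow from \cite{Vishik,ABC} the scheme of
prescribing a symmetric flow, defining the force as its residual, and breaking the
symmetry. The instability is different: those works use an unstable vortex at high
Reynolds number, whereas the Reynolds number of our layers tends to zero. A cascade
from small to large scales is used in another way by Coiculescu and Palasek
\cite{CP}. The observation that shearing a stratified viscosity can destabilize a
flow goes back to Yih \cite{Yih}.

\paragraph{\textbf{Organization of the paper}}
Section~\ref{sec:statements} defines the symmetric solution and states the
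estimates. They are proved in Section~\ref{sec:proofs}, and Theorem~\ref{th1} is
deduced in Section~\ref{sec:proof}. The appendices recall the existence theory and
prove Theorem~\ref{th2}.

\section{Statement of the main estimates}\label{sec:statements}

We set $\beta=\frac14\big(\frac dq-1\big)\in(0,\frac14]$ and $\alpha=\beta/4$. The
parameter $\lambda\geqslant16$ satisfies $\lambda^\beta\geqslant4$ and is fixed in
Lemma~\ref{lem:step}. We write
\[
r_j=\lambda^{-j},\qquad t_j=2^{-j},\qquad A_j=\lambda^{\beta j},\qquad
K_j=A_j^2,\qquad h=\lambda^{-d-2}.
\]
The letter $C$ denotes constants depending only on $d$. The constants $C_*$, $C_1$,
$C_2$ may also depend on $q$, $\rho_*$, $\mu$, $\lambda$ and the profiles $\chi$,
$a$, $\zeta$ below, but never on the indices $j$ and $n$. We abbreviate
$\norm{\cdot}=\norm{\cdot}_{L^2(\R^d)}$. Outside $B$, velocities are extended by zero
and densities by $\rho_*$.

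\subsection{The symmetric solution}
Let $y'=(y_1,y_2)$, let $\theta$ be the polar angle of $y'$, and let $Z$ be the
generator of the rotations, so that $Z\cdot\nabla=\partial_\theta$. We define a layer
$\cR$, a phase $\phi$, an integer $m$ and a constant $c_d$ by
\begin{align*}
d=2:&\quad \cR=\big\{\big||y|-1\big|\leqslant h\big\},
&&\phi=|y|,&&m=2,&&c_2=\tfrac1{2\pi};\\
d=3:&\quad \cR=\big\{\big||y'|-1\big|\leqslant h,\ |y_3-1|\leqslant h^2\big\},
&&\phi=y_3,&&m=1,&&c_3=\tfrac{3}{16\sqrt2\,\pi}.
\end{align*}
In both cases $\cR\subset\{3/4<|y|<2\}$. We put $\nu=\nabla\phi$ and
$\mathbb E=\nu\otimes Z+Z\otimes\nu$. We fix a smooth, non-negative,
rotation-invariant function $\chi$ supported in $\cR$, with
\[
\int\chi^2=1,\qquad \norm{\chi}_{L^\infty}^2\leqslant C|\cR|^{-1},
\]
and a non-negative $a\in C_c^\infty((0,1))$ with integral one.

Let $n$ be a large integer. The density of the symmetric solution is
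\begin{equation}\label{rhobar}
\bar\rho=\rho_*+\sum_{j\geqslant n}\rho_j,\qquad
\rho_j(x)=\sqrt2\,A_j^{-1}\big(\chi\sin(K_j\phi)\big)(x/r_j).
\end{equation}
The functions $\rho_j$ have disjoint supports. Let $(M_j)_{j>n}$ be amplitudes in
$[0,M_*]$, where $M_*=4\lambda^{d+1}/c_d$. For $j>n$ and
$t\in I_j:=[t_j,t_{j-1}]$, we set
\begin{equation}\label{ubar}
\bar u(t,x)=\frac{\mu_*}{\mu_*'}\,\frac{M_j}{A_j^2t_j}\,
a\Big(\frac{t-t_j}{t_j}\Big)\,\rho_j(x)\,Z(x).
\end{equation}
We let $\bar u=0$ for $t=0$ and for $t\geqslant t_n$. Finally,
\begin{equation}\label{force}
f=\bar\rho\,\dot{\bar u}-\dvg\big(2\mu(\bar\rho)\D\bar u\big),\qquad
\dot{\bar u}=\partial_t\bar u+\bar u\cdot\nabla\bar u .
\end{equation}

\begin{lemma}\label{lem:base}
For $n$ large, $(\bar\rho,\bar u)$ is a weak solution of \eqref{INS} on $[0,1]$ with
force \eqref{force} and data $(\bar\rho,0)$. The field $\bar u$ is Lipschitz in
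$(t,x)$. Moreover $\norm{\bar\rho-\rho_*}_{C^\alpha}\leqslant C_*\lambda^{-\beta n/2}$
and, for $t\in I_j$,
\[
\norm{\bar u(t)}_{C^{1+\alpha}}\leqslant C_*\lambda^{-\beta j/8},\qquad
\norm{f(t)}_{L^q}\leqslant C_*\lambda^{-2\beta j}.
\]
In particular $\bar u\in C([0,1],C^{1+\alpha})$ and $f\in C([0,1],L^q)$.
\end{lemma}

\subsection{The limit model}
Let $S\in L^2(\R^d)$ be real, supported in $\cR$, and even if $d=2$. The Stokes system
\begin{equation}\label{stokes}
-\Delta W+\nabla\pi=\dvg(S\,\mathbb E),\qquad\dvg W=0\qquad\text{in }\R^d
\end{equation}
has a unique solution with $\nabla W\in L^2$ and $W/|y|\in L^2$. It is odd if $d=2$.
We use here, and repeatedly below, Hardy's inequality
\begin{equation}\label{hardy}
\big\lVert W/|y|\big\rVert\leqslant2\norm{\nabla W}.
\end{equation}
For $d=2$ it holds for odd fields, because their Cartesian components have zero mean
on circles. We define
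\[
\cT S=W\cdot\nu,\qquad z[S]=\int S\,e^{-im\theta}\,dy .
\]

\begin{lemma}\label{lem:T}
For such $S$, for $y\in\cR$ and for $k\geqslant1$, we have
\begin{gather}
\int S\,\cT S=0,\qquad
\big|z[\chi^2\cT S]\big|\leqslant Ch\norm{S}_{L^1},\label{T1}\\
\Big|\lambda^{(d-1)k}\,\cT S(\lambda^ky)-c_d\Real\big(iz[S]e^{im\theta}\big)\Big|
\leqslant C\lambda^{-1}\norm{S}_{L^1}.\label{T2}
\end{gather}
\end{lemma}

For $k_*\in\{1,2,\dots,\infty\}$ we introduce the envelope
\begin{equation}\label{envelope}
\fb(y)=\sum_{0\leqslant k\leqslant k_*}\lambda^{-(1+\beta)k}\chi(y/\lambda^k).
\end{equation}

\begin{lemma}\label{lem:model}
Let $\xi\in C([0,1],L^2(\R^d))$ be real, even if $d=2$, and solve
\begin{equation}\label{model}
\partial_s\xi=-Ma(s)\,\fb\,\cT(\chi\xi).
\end{equation}
Assume that $\norm{\xi(0)}\leqslant2$, that $z_*=z[\chi\xi(0)]$ satisfies
$\frac12\leqslant|z_*|\leqslant2$, and that $M=2\lambda^{d+1}/(c_d|z_*|)$. Then
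$\sup_s\norm{\xi(s)-\xi(0)}\leqslant C_2$. Moreover, the function
$\xi^\sharp(y)=\lambda^{\beta-1}\big(\xi(1)-\xi(0)\big)(\lambda y)$ satisfies
\begin{equation}\label{sharp}
\Big\lVert\xi^\sharp+2\chi\Real\Big(i\frac{z_*}{|z_*|}e^{im\theta}\Big)
\Big\rVert_{L^2(\{|y|>1/4\})}\leqslant C\lambda^{-1}.
\end{equation}
\end{lemma}

\subsection{Transfer from one layer to the next}
Fix a smooth radial function $\zeta$, non-decreasing in $|y|$, equal to $0$ for
$|y|\leqslant1/4$ and to $1$ for $|y|\geqslant1/2$. To a state
$(\rho,u)\in L^\infty(B)\times H$ and an integer $j\geqslant n$ we associate
\[
\gamma_j(y)=\frac{(\rho-\bar\rho)(r_jy)}{A_jr_j},\qquad
z_j=z\big[\sqrt2\,\chi\cos(K_j\phi)\,\gamma_j\big],\qquad
\cE_j=\frac{t_j}{r_j^{d+2}}\int_B\rho|u|^2 .
\]
The number $z_j$ measures the displacement of the $j$-th layer. It vanishes when
$\rho$ is rotation invariant. Given $E_*>0$, we say that the state is
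\emph{admissible at level $j$} if
\begin{equation}\label{adm}
\norm{\rho-\rho_*}_{L^\infty}\leqslant5\norm{\chi}_{L^\infty}A_n^{-1},\qquad
\norm{\zeta\gamma_j}\leqslant2,\qquad\tfrac12\leqslant|z_j|\leqslant2,\qquad
\cE_j\leqslant E_* .
\end{equation}
When $d=2$, admissible states and the weak solutions issued from them are also
required to have even density and odd velocity.

\begin{lemma}\label{lem:step}
There exist $\lambda$, $E_*$ and $n_0$ such that the following holds for
$j>n\geqslant n_0$. Take a state which is admissible at level $j$, and set
\begin{equation}\label{Mj}
M_j=\frac{2\lambda^{d+1}}{c_d|z_j|}\in[0,M_*].
\end{equation}
Then every weak solution on $I_j$, with the force \eqref{force} and this state as
initial data, is admissible at level $j-1$ at time $t_{j-1}$.
\end{lemma}

\section{Proofs of the main estimates}\label{sec:proofs}

\subsection{Proof of Lemma \ref{lem:base}}
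Since $Z\cdot\nabla\rho_j=0$ for all $j$, we have $\dvg\bar u=0$ and
$\bar u\cdot\nabla\bar\rho=0$. The momentum equation holds by \eqref{force}, with
$p=0$. For $t\in I_j$, both $\bar u(t)$ and $f(t)$ are supported in $r_j\cR$, and on
this set
\[
|\nabla^l\rho_j|\leqslant C_*A_j^{-1}\Big(\frac{K_j}{r_j}\Big)^l,\qquad
|\nabla^l\bar u|+t_j|\partial_t\nabla^l\bar u|
\leqslant C_*\frac{r_j}{A_j^3t_j}\Big(\frac{K_j}{r_j}\Big)^l,\qquad l=0,1,2.
\]
In particular $|\nabla\bar u|\leqslant C_*2^j\lambda^{-\beta j}\leqslant
C_*\lambda^{-\beta j/2}$, and $\partial_t\bar u$ is bounded. The H\"older bounds
follow by interpolation, because $(K_j/r_j)^\alpha\leqslant\lambda^{3\beta j/8}$.
Since $r_j^2\leqslant t_j$, we also get $|f|\leqslant C_*A_j/(t_jr_j)$. Hence
\[
\norm{f(t)}_{L^q}\leqslant C_*2^j\lambda^{\beta j}r_j^{d/q-1}
=C_*2^j\lambda^{-3\beta j}\leqslant C_*\lambda^{-2\beta j}.
\]
The fields $\bar u$ and $f$ vanish near the endpoints of each $I_j$ and tend to zero
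as $t\to0$, which gives continuity in time. Testing with $\bar u$ yields equality in
\eqref{energy}.\qed

\subsection{Proof of Lemma \ref{lem:T}}
By density, we may assume that $S$ is smooth.

\paragraph{\textbf{The case $d=2$}}
Write $W=\nabla^\perp\psi$, so that $W\cdot\nu=-r^{-1}\partial_\theta\psi$ in polar
coordinates. For a test field $\nabla^\perp\varphi$ we have
\[
\mathbb E:\nabla\nabla^\perp\varphi=r\,L\varphi,\qquad
L=\partial_r^2-r^{-1}\partial_r-r^{-2}\partial_\theta^2 .
\]
Thus \eqref{stokes} reads $\int\Delta\psi\,\Delta\varphi=-\int rS\,L\varphi$. Expand
$S=\sum_lS_l(r)e^{il\theta}$. Only even $l$ occur, and $l=0$ does not contribute to
$\cT S$. For $l\geqslant2$, the Green function of $\Delta^2$ on the $l$-th mode, with
respect to the measure $\varrho\,d\varrho$, is
\[
G_l(r,\varrho)=\frac1{8l}\Big(\frac{r_<^l\,r_>^{2-l}}{l-1}
-\frac{r_<^{l+2}\,r_>^{-l}}{l+1}\Big),\qquad
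r_<=\min(r,\varrho),\quad r_>=\max(r,\varrho).
\]
On this mode $L\varrho^p=(p(p-2)+l^2)\varrho^{p-2}$. With $\tau=r_</r_>$, we find
\[
L_\varrho G_l=\tfrac14\tau^{l-2}(1-\tau^2)\ \text{ if }\varrho<r,\qquad
L_\varrho G_l=\tfrac14\tau^{l}(1-\tau^2)\ \text{ if }\varrho>r.
\]
Since $\psi_l(r)=-\int L_\varrho G_l\,S_l(\varrho)\,\varrho^2d\varrho$, both cases
combine into
\begin{equation}\label{T2d}
(\cT S)_l(r)=\frac{il}{4}\int_0^\infty\tau^{|l|-1}(1-\tau^2)\,
S_l(\varrho)\,\varrho\,d\varrho .
\end{equation}
The kernel is $i$ times a real symmetric function, so $\int S\,\cT S=0$. Note that
$\int|S_l|\varrho\,d\varrho\leqslant\norm{S}_{L^1}$. If $r$ and $\varrho$ both lie in
$[1-h,1+h]$, then $1-\tau^2\leqslant Ch$, which gives the second part of \eqref{T1}.

If instead $r\in\lambda^k[1-h,1+h]$, then $\tau=\lambda^{-k}(1+O(h))$. Since
$\int S_2\,\varrho\,d\varrho=z[S]/2\pi$, the modes $l=\pm2$ contribute
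\[
\frac{\lambda^{-k}}{2\pi}\Real\big(iz[S]e^{2i\theta}\big)
+O\big(\lambda^{-k}(h+\lambda^{-2})\norm{S}_{L^1}\big).
\]
The modes $|l|\geqslant4$ contribute $O(\lambda^{-3k}\norm{S}_{L^1})$. This proves
\eqref{T2}.

\paragraph{\textbf{The case $d=3$}}
Here $\nu=e_3$ and $\dvg(S\mathbb E)=\partial_3S\,Z+\partial_\theta S\,e_3$. Hence
$\Delta\pi=2\partial_3\partial_\theta S$ and
\[
W_3=\big((-\Delta)^{-1}+2\partial_3^2\Delta^{-2}\big)\partial_\theta S .
\]
The kernels of $(-\Delta)^{-1}$ and $\Delta^{-2}$ are $1/(4\pi|x|)$ and
$-|x|/(8\pi)$. Therefore
\begin{equation}\label{T3d}
\cT S=\Gamma*\partial_\theta S,\qquad\Gamma(x)=\frac{x_3^2}{4\pi|x|^3}.
\end{equation}
Convolution with $\Gamma$ is symmetric and commutes with $\partial_\theta$, so
$\int S\,\cT S=0$. Next,
$z[\chi^2\cT S]=i\int S\;\Gamma*(\chi^2e^{-i\theta})$. Since
$\int_{\R^2}\Gamma\,dx'=|x_3|/2$, we have on $\cR$
\[
\Gamma*\chi^2\leqslant\norm{\chi}_{L^\infty}^2\int_{|x_3|\leqslant2h^2}
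\frac{|x_3|}2\,dx_3\leqslant Ch^{-3}h^4=Ch.
\]
This proves \eqref{T1}. Finally, for $|x|\geqslant8$, an integration by parts gives
\[
\cT S(x)=\int S(y)\,Z(y)\cdot(\nabla\Gamma)(x-y)\,dy
=\frac{3x_3^2|x'|}{4\pi|x|^5}\Real\Big(i\,z\big[|y'|S\big]e^{i\theta}\Big)
+O\big(|x|^{-3}\norm{S}_{L^1}\big),
\]
where $\theta$ is the angle of $x$. On $\cR$ we have $|y'|=1+O(h)$. On
$\lambda^k\cR$ the prefactor equals $c_3\lambda^{-2k}(1+O(h))$. This proves
\eqref{T2}.\qed

\subsection{Proof of Lemma \ref{lem:model}}
On $\cR$ we have $\fb=\chi$. By the first part of \eqref{T1},
$\norm{\xi(s)}_{L^2(\cR)}$ is constant, and so $\norm{\chi\xi(s)}_{L^1}\leqslant2$.
By the second part, and since $Mh\leqslant C\lambda^{-1}$,
\[
\big|z[\chi\xi(s)]-z_*\big|\leqslant C\lambda^{-1}\qquad\text{for all }s\in[0,1].
\]
We insert this in \eqref{T2} and integrate \eqref{model}. For $y\in\cR$ and
$1\leqslant k\leqslant k_*$, we obtain
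\[
\lambda^{\beta-1}\big(\xi(s)-\xi(0)\big)(\lambda^ky)
=-2\lambda^{-(d+\beta)(k-1)}\chi(y)\Big(\int_0^sa\Big)
\Big[\Real\Big(i\frac{z_*}{|z_*|}e^{im\theta}\Big)+O(\lambda^{-1})\Big].
\]
Away from the layers $\lambda^k\cR$, the function $\xi$ is constant in time. Summing
over $k$ gives the bound on $\norm{\xi(s)-\xi(0)}$. For $s=1$, the term $k=1$ is the
main term of \eqref{sharp}. A term with $k\geqslant2$ contributes at most
$C\lambda^{-(k-1)d/2}$ to the $L^2$ norm of $\xi^\sharp$. The layer $k=0$ corresponds
to $|y|\leqslant2/\lambda$, which is excluded from \eqref{sharp}.\qed

\subsection{Basic a priori estimates}\label{sec:basic}
Let $(\rho,u)$ be a weak solution on $I_j$ as in Lemma~\ref{lem:step}. Put
$g=\rho-\bar\rho$ and $w=u-\bar u$. We recall from \cite{DL} that bounded solutions of
transport equations with velocity in $L^2_tH^1_0$ are renormalized. In particular,
the first bound in \eqref{adm} persists.

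\paragraph{\textbf{Relative energy}}
We test the momentum equation with $\bar u$ and the mass equation with
$|\bar u|^2/2$. Combining the results with \eqref{energy} and \eqref{force}, we get
\begin{equation}\label{rel}
\begin{aligned}
\frac12\Big[\int\rho|w|^2\Big]_{t_j}^t+\int_{t_j}^t\!\!\int2\mu(\rho)|\D w|^2
\leqslant-\int_{t_j}^t\!\!\int\Big(&2\big(\mu(\rho)-\mu(\bar\rho)\big)\D\bar u:\D w\\
&+g\,\dot{\bar u}\cdot w+\rho\,(w\cdot\nabla\bar u)\cdot w\Big).
\end{aligned}
\end{equation}

\paragraph{\textbf{Rescaling}}
We pass to the variables $x=r_jy$, $t=t_j(1+s)$, with $s\in[0,1]$, and write
\[
g=A_jr_j\,\gamma,\qquad\bar u=\frac{r_j}{t_j}\bar U,\qquad
w=\frac{r_j^2}{t_j}W,\qquad U=\bar U+r_jW,\qquad\eps=\frac{r_j^2}{t_j}.
\]
Thus $\gamma(0)$ is the function $\gamma_j$ of \eqref{adm}. The quantity
$\cE(s)=\eps\int\rho|W|^2dy$ satisfies $\cE(0)=\cE_j$, because $\bar u(t_j)=0$.

The region $\{|y|>1/8\}$ meets only the layers with index between $n$ and $j$. There,
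$\nabla_y\bar\rho=A_j(b\nu+e)$, with
\[
b(y)=\sum_{k=0}^{j-n}\lambda^{-(1+\beta)k}\sqrt2\,
\big(\chi\cos(K_{j-k}\phi)\big)(y/\lambda^k),
\]
and
\begin{equation}\label{be}
|b|\leqslant C_*|y|^{-1-\beta},\qquad|e|\leqslant C_*K_n^{-1}|y|^{-1-\beta},\qquad
|\nabla b|\leqslant C_*K_j .
\end{equation}
The field $\bar U$ is supported in $\cR$. Since $\D Z=0$, it satisfies
\begin{equation}\label{Ubar}
|\bar U|+|\partial_s\bar U|+|\nabla\bar U|\leqslant C_*A_j^{-1},\qquad
2\D\bar U=\frac{\mu_*}{\mu_*'}\frac{M_ja(s)}{A_j}
\big(b\,\mathbb E+O(K_j^{-1})\big)\mathbf 1_\cR .
\end{equation}
Subtracting the equations for the two solutions, we find
\begin{gather}
\partial_s\gamma+\dvg(\gamma U)=-W\cdot(b\nu+e)\qquad\text{in }\{|y|>1/8\},
\label{eqgamma}\\
\eps\big(\partial_s(\rho W)+\partial_i(\rho U_iW)\big)+R+\nabla\pi
=\dvg\big(2\mu(\rho)\D W+G\big)\qquad\text{in }\{|y|<r_j^{-1}\},\label{eqW}
\end{gather}
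where
\[
G=2r_j^{-1}\big(\mu(\rho)-\mu(\bar\rho)\big)\D\bar U,\qquad
R=\eps\big(A_j\gamma\,(\partial_s\bar U+\bar U\cdot\nabla\bar U)
+\rho\,W\cdot\nabla\bar U\big).
\]
By \eqref{Ubar},
\begin{equation}\label{GR}
|G|\leqslant C_*|\gamma|\mathbf 1_\cR,\qquad
|R|\leqslant C_*\eps\big(|\gamma|+|W|\big)\mathbf 1_\cR .
\end{equation}

\paragraph{\textbf{Uniform bounds}}
In the new variables, the right-hand side of \eqref{rel} becomes
$-\iint(G:\D W+R\cdot W)$. For $n$ large, $\mu(\rho)\geqslant\mu_*/2$ and $\eps$ is
small. Using $2\norm{\D W}^2=\norm{\nabla W}^2$, \eqref{hardy} and \eqref{GR}, we
obtain
\begin{equation}\label{E}
\cE(s)+\frac{\mu_*}2\int_0^s\norm{\nabla W}^2
\leqslant\cE(0)+C_1\int_0^s\norm{\zeta\gamma}^2 .
\end{equation}
Let $\tilde\zeta$ be either $\zeta$ or $\zeta(\cdot/\lambda)$. In both cases
$\tilde\zeta\leqslant\zeta$ and $\bar U\cdot\nabla\tilde\zeta=0$. The renormalized
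form of \eqref{eqgamma} gives
\begin{equation}\label{N}
\frac12\frac d{ds}\norm{\tilde\zeta\gamma}^2
=-\int\tilde\zeta^2\gamma\,b\,W\cdot\nu-\int\tilde\zeta^2\gamma\,W\cdot e
+r_j\int\gamma^2\tilde\zeta\,W\cdot\nabla\tilde\zeta .
\end{equation}
We have $r_j|\gamma|=|g|/A_j\leqslant C_*A_j^{-1}$. By \eqref{be} and \eqref{hardy},
the three terms on the right are bounded by
$C_*\norm{\tilde\zeta\gamma}\norm{\nabla W}$ times $1$, $K_n^{-1}$ and $A_j^{-1}$,
respectively. With \eqref{E}, \eqref{adm} and Gr\"onwall's lemma, this yields
\begin{equation}\label{unif}
\sup_{s\in[0,1]}\norm{\zeta\gamma(s)}^2+\int_0^1\norm{\nabla W}^2
\leqslant C_*(1+E_*).
\end{equation}

\subsection{Proof of Lemma \ref{lem:step}}
For a given $\lambda$ we set
\[
E_*=C_1(2+C_2)^2,
\]
with $C_1$ from \eqref{E} and $C_2$ from Lemma~\ref{lem:model}. Neither constant
depends on $E_*$. Suppose that the conclusion fails for a sequence of indices
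$j_\ell>n_\ell\to\infty$ and of weak solutions. We show that this is impossible if
$\lambda$ is large. We use the notation of Section~\ref{sec:basic} with a subscript
$\ell$, and extract subsequences freely.

We may assume that $j_\ell-n_\ell\to k_*\in\{1,2,\dots,\infty\}$ and that
$z_{j_\ell}\to z_*$. Then $M_{j_\ell}\to M=2\lambda^{d+1}/(c_d|z_*|)$. By
\eqref{unif} and \eqref{hardy}, we may also assume that $\nabla W_\ell$ and
$W_\ell/|y|$ converge weakly in $L^2((0,1)\times\R^d)$ to $\nabla W$ and $W/|y|$. All
the frequencies in $b_\ell$ tend to infinity. Hence
\begin{equation}\label{b2}
b_\ell^2\rightharpoonup\fb^2\qquad\text{weakly-$*$ in }L^\infty(\R^d),
\end{equation}
with $\fb$ given by \eqref{envelope}.

\paragraph{\textbf{Step 1: the limit of the displacement}}
Put $\Xi_\ell=b_\ell\gamma_\ell$. Since $\zeta=1$ on the support of $b_\ell$, this
sequence is bounded in $L^\infty_sL^2_y$. As $\bar U_\ell\cdot\nabla b_\ell=0$,
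equation \eqref{eqgamma} gives
\[
\partial_s\Xi_\ell=-b_\ell^2\,W_\ell\cdot\nu-b_\ell\,W_\ell\cdot e_\ell
-\dvg(\Xi_\ell U_\ell)+r_{j_\ell}\gamma_\ell\,W_\ell\cdot\nabla b_\ell .
\]
The product $\zeta\gamma_\ell W_\ell$ is bounded in $L^2_sL^{3/2}_\loc$, and
$r_jK_j=\lambda^{(2\beta-1)j}\to0$. By \eqref{be} and \eqref{Ubar}, the last three
terms therefore tend to zero in $L^2_sW^{-1,3/2}_\loc$. The first term is bounded in
$L^2_{s,y}$. It converges weakly to $-\fb^2W\cdot\nu$, by \eqref{b2} and because time
averages of $W_\ell$ converge strongly in $L^2_\loc$. The Arzel\`a--Ascoli theorem
gives
\begin{equation}\label{Xi}
\Xi_\ell\to\Xi\quad\text{in }C([0,1],L^2_{\mathrm{weak}})\text{ and in }
C([0,1],H^{-1}_\loc),\qquad\partial_s\Xi=-\fb^2\,W\cdot\nu .
\end{equation}
For every $\varphi\in C_c^\infty(\R^d)$, \eqref{b2} and the Cauchy--Schwarz
inequality imply
\[
\Big|\int\tilde\zeta\,\Xi(s)\varphi\Big|
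\leqslant\norm{\fb\varphi}\liminf_\ell\norm{\tilde\zeta\gamma_\ell(s)} .
\]
Consequently $\Xi=\fb\xi$, where $\xi$ vanishes on $\{\fb=0\}$ and
\begin{equation}\label{xi}
\norm{\tilde\zeta\xi(s)}\leqslant\liminf_\ell\norm{\tilde\zeta\gamma_\ell(s)},\qquad
\partial_s\xi=-\fb\,W\cdot\nu\in L^2_{s,y}.
\end{equation}
In particular $\norm{\xi(0)}\leqslant2$. By the definition of $z_j$ and \eqref{Xi},
$z[\chi\xi(0)]=z_*$.

\paragraph{\textbf{Step 2: the limit of the velocity}}
We test \eqref{eqW} with a divergence-free field in $C_c^\infty((0,1)\times\R^d)$.
The terms carrying a factor $\eps_\ell$, including $R_\ell$, tend to zero by
\eqref{unif} and \eqref{GR}. By \eqref{adm}, the densities converge uniformly to
$\rho_*$. Hence the viscosities converge uniformly to $\mu_*$, and
\[
\mu(\rho)-\mu(\bar\rho)=\big(\mu_*'+o(1)\big)A_jr_j\gamma
\]
uniformly along the sequence. By \eqref{Ubar} and \eqref{Xi}, $G_\ell$ converges
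weakly in $L^2$ to $\mu_*Ma\,\chi\xi\,\mathbb E$. Thus, for almost every $s$, the
field $W(s)$ solves \eqref{stokes} with $S=Ma(s)\chi\xi(s)$. Together with
\eqref{xi}, this shows that $\xi$ solves \eqref{model}. All the hypotheses of
Lemma~\ref{lem:model} hold.

\paragraph{\textbf{Step 3: the limit of the norms}}
We integrate \eqref{N} in time. Its last two terms tend to zero. The first one
contains $\Xi_\ell\,W_\ell\cdot\nu$. On bounded sets we pass to the limit by pairing
the strong convergence \eqref{Xi} with the weak convergence of $W_\ell$ in
$L^2_sH^1_\loc$. The region $\{|y|>\varrho\}$ contributes $O(\varrho^{-\beta})$
uniformly in $\ell$, by \eqref{be}, \eqref{hardy} and \eqref{unif}. Therefore
\[
\norm{\tilde\zeta\gamma_\ell(s)}^2-\norm{\tilde\zeta\gamma_\ell(0)}^2
\longrightarrow-2\int_0^s\!\!\int\tilde\zeta^2\,\fb\,\xi\,W\cdot\nu
=\norm{\tilde\zeta\xi(s)}^2-\norm{\tilde\zeta\xi(0)}^2 .
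\]
We have $\norm{\tilde\zeta\xi(0)}\leqslant2$ and
$\norm{\tilde\zeta\gamma_\ell(0)}\leqslant2$. Expanding the square, we deduce
\begin{equation}\label{limsup}
\limsup_\ell\norm{\tilde\zeta\gamma_\ell(s)}
\leqslant2+\big\lVert\tilde\zeta\big(\xi(s)-\xi(0)\big)\big\rVert .
\end{equation}

\paragraph{\textbf{Step 4: conclusion}}
The quantities at level $j-1$ and time $t_{j-1}$ are given by
\[
\gamma_{j-1}(y)=\lambda^{\beta-1}\gamma(1,\lambda y),\qquad
\cE_{j-1}=2\lambda^{-d-2}\cE(1).
\]
We check the three remaining conditions in \eqref{adm}.
\begin{itemize}
\item We apply \eqref{limsup} with $\tilde\zeta=\zeta(\cdot/\lambda)$ and $s=1$.
The main term in \eqref{sharp} has norm $\sqrt2$, so
\[
\limsup_\ell\norm{\zeta\gamma_{j_\ell-1}}
\leqslant2\lambda^{\beta-1-d/2}+\norm{\zeta\xi^\sharp}\leqslant\sqrt2+C\lambda^{-1}.
\]
\item On $\cR$ we have
$\sqrt2\chi\cos(K_{j-1}\phi)=\lambda^{1+\beta}b(\lambda\,\cdot)$ and
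$\chi=\lambda^{1+\beta}\fb(\lambda\,\cdot)$. By \eqref{Xi} and \eqref{sharp},
\[
z_{j_\ell-1}\longrightarrow z[\chi\xi^\sharp]
+\lambda^{\beta-1}z\big[\chi\,\xi(0,\lambda\,\cdot)\big]
=-i\frac{z_*}{|z_*|}+O(\lambda^{-1}).
\]
\item We apply \eqref{limsup} with $\tilde\zeta=\zeta$. By \eqref{E}, \eqref{unif} and
Fatou's lemma,
\[
\limsup_\ell\cE_{j_\ell-1}\leqslant2\lambda^{-d-2}\big(E_*+C_1(2+C_2)^2\big)
\leqslant E_*/2 .
\]
\end{itemize}
The constants in the first two items depend only on $d$. We fix $\lambda$ so large
that both errors are at most $1/4$. The final states are then admissible at level
$j_\ell-1$ for $\ell$ large, which is a contradiction.\qed

\section{Proof of the main result}\label{sec:proof}

We take $\lambda$, $E_*$ and $n_0$ from Lemma~\ref{lem:step}. We fix $n\geqslant n_0$
so large that Lemma~\ref{lem:base} gives
\[
\norm{\bar\rho-\rho_*}_{C^\alpha}+\sup_t\norm{f(t)}_{L^q}\leqslant\epsilon
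\]
for every choice of amplitudes in $[0,M_*]$. We set $\rho_0=\bar\rho$.

\subsection{Construction of approximate solutions}
For $J>n$, we perturb the $J$-th layer:
\[
\rho_0^J(x)=\bar\rho(x)+2\sqrt2\,A_Jr_J
\big(\chi\cos(K_J\phi)\cos(m\theta)\big)(x/r_J).
\]
Since $A_Jr_J\leqslant A_J^{-1}$, the first condition in \eqref{adm} holds, and
$\rho_0^J\to\rho_0$ uniformly. For the state $(\rho_0^J,0)$ we have $\cE_J=0$ and, as
$J\to\infty$,
\[
z_J=2\int\chi^2\cos^2(K_J\phi)\to1,\qquad
\norm{\zeta\gamma_J}^2=4\int\chi^2\cos^2(K_J\phi)\to2 .
\]
So this state is admissible at level $J$ for $J$ large.

We now construct amplitudes $(M_j^J)_{j>n}$ and a weak solution $(\rho^J,u^J)$ with the
corresponding force $f^J$.
\begin{itemize}
\item We set $M_j^J=0$ for $j>J$. On $[0,t_J]$ the force vanishes, and we take
$(\rho^J,u^J)=(\rho_0^J,0)$.
\item Let $n<j\leqslant J$, and suppose that the solution is defined up to time $t_j$,
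where it is admissible at level $j$. We define $M_j^J$ by \eqref{Mj} and continue the
solution over $I_j$ by Lemma~\ref{lem:exist}. By Lemma~\ref{lem:step}, it is admissible
at level $j-1$ at time $t_{j-1}$.
\item On $[t_n,1]$ we continue the solution with zero force.
\end{itemize}
The energy inequalities on consecutive intervals add up. Hence $(\rho^J,u^J)$ is a weak
solution on $[0,1]$, and
\begin{equation}\label{zJ}
\big|z_j\big(\rho^J(t_j)\big)\big|\geqslant\tfrac12\qquad
\text{for }n\leqslant j\leqslant J .
\end{equation}

\subsection{Passage to the limit and final steps}
By a diagonal argument, $M_j^J\to M_j\in[0,M_*]$ for every $j>n$ along a subsequence.
Let $\bar u$ and $f$ be given by \eqref{ubar} and \eqref{force} with these amplitudes.
The bound on the force in Lemma~\ref{lem:base} is uniform and tends to zero as
$j\to\infty$. Hence $f^J\to f$ in $C([0,1],L^q)$, and therefore in
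$L^2((0,1),H^{-1})$.

By Lemma~\ref{lem:base}, $(\rho_0,\bar u)$ is a symmetric weak solution with force $f$,
data $(\rho_0,0)$ and the stated regularity. By Lemma~\ref{lem:exist}, a further
subsequence of $(\rho^J,u^J)$ converges to a weak solution $(\rho,u)$ with the same
force and the same data. Moreover $\rho^J\to\rho$ in $C([0,1],L^1)$. Each $z_j$ is a
continuous affine function of $\rho\in L^1$, so \eqref{zJ} gives
\[
\big|z_j\big(\rho(t_j)\big)\big|\geqslant\tfrac12\qquad\text{for all }j\geqslant n .
\]
Thus $\rho(t_j)$ is not rotation invariant for any $j\geqslant n$.

The data and the force are symmetric. Rotating $(\rho,u)$ by an angle $\vartheta$
therefore gives another weak solution, and it multiplies $z_n$ by $e^{-im\vartheta}$.
These solutions are pairwise distinct for $\vartheta\in[0,2\pi/m)$. The proof of
Theorem~\ref{th1} is complete.\qed

\subsection{Comparison with constant viscosity}\label{sec:constant}
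We prove the second item of Remark~\ref{rem:scope}. Keep $(\bar\rho,\bar u)$, replace
$\mu$ by the constant $\mu_*$ in \eqref{INS} and \eqref{force}, and let $(\rho,u)$ be
any weak solution with data $(\bar\rho,0)$. We have
$|\nabla\bar\rho|\leqslant C_*|x|^{-1-\beta}$ with $\beta\leqslant1/4$, so
$\bar\rho\in W^{1,3/2}(B)$. The equation
$\partial_tg+\dvg(gu)=-w\cdot\nabla\bar\rho$ then gives
\[
\norm{g(t)}_{L^{6/5}}\leqslant\int_0^t\norm{w}_{L^6}\norm{\nabla\bar\rho}_{L^{3/2}}
\leqslant C_*\int_0^t\norm{\nabla w}.
\]
Inequality \eqref{rel} holds from time $0$, because $\bar u$ is Lipschitz. The first
term on its right-hand side now vanishes, and $\dot{\bar u}$ and $\nabla\bar u$ are
bounded. Hence
\[
\norm{w(t)}^2+\int_0^t\norm{\nabla w}^2
\leqslant C_*\int_0^t\big(\norm{g}_{L^{6/5}}^2+\norm{w}^2\big).
\]
Gr\"onwall's lemma gives $w=0$ and $g=0$.

\appendix
\section{Existence and stability of weak solutions}

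We use the following form of the theory of \cite[Chapter~2]{Lions}; see also
\cite{AKM,Simon} and \cite[Chapter~VI]{BF}.

\begin{lemma}\label{lem:exist}
Let $\mu$ be continuous and positive on a compact interval $\mathcal I\subset(0,\infty)$.
\begin{enumerate}
\item Let $\rho_0$ take its values in $\mathcal I$, let $u_0\in H$ and let
$f\in L^2_tH^{-1}_x$. Then \eqref{INS} has a weak solution with these data. If
$\rho_0$ is even and $u_0$, $f$ are odd in $x$, it can be chosen with $\rho$ even and
$u$ odd.
\item Let $(\rho^J,u^J)$ be weak solutions with zero initial velocity and densities in
$\mathcal I$. Assume that $\rho^J_0\to\rho_0$ in $L^1$ and $f^J\to f$ in
$L^2_tH^{-1}_x$. Then a subsequence converges, in $C_tL^1_x\times L^2_{t,x}$, to a weak
solution with data $(\rho_0,0)$ and force $f$.
\end{enumerate}
\end{lemma}

The references write the force as $\rho F$, but its form plays no role. We recall the
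argument for (2). By \eqref{energy}, $u^J$ is bounded in $L^\infty_tH\cap L^2_tV$, and
a subsequence converges weakly to some $u$. The stability theorem of \cite{DL} gives
$\rho^J\to\rho$ in $C_tL^p_x$ for all $p<\infty$. The momentum equation bounds
$\partial_t\mathbb P(\rho^Ju^J)$ in $L^{4/3}_tV'$, so that
$\mathbb P(\rho^Ju^J)\to\mathbb P(\rho u)$ in $C_tV'$. Pairing with $u^J$ yields
$\iint\rho^J|u^J|^2\to\iint\rho|u|^2$, and hence $u^J\to u$ in $L^2_{t,x}$. This
suffices to pass to the limit in the equations.

The map $v\mapsto\mathbb P(\rho(t)v)$ is uniformly coercive on $H$. It follows that $u$
is weakly continuous in time and that $u^J(t)\rightharpoonup u(t)$ for every $t$. Then
\eqref{energy} follows by lower semicontinuity.

Part (1) is obtained in the same way from the semi-Galerkin approximations of the
references. In the symmetric case one uses a basis of odd fields. The equation against
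even test fields then holds by parity.

\section{Forces proportional to the density}\label{app:mass}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\mathbb T^d=(\R/2\pi\mathbb Z)^d$ and $\sigma=a_1+a_2<1$. For small $\delta>0$, set
\[
\rho_0=\rho_*+\delta\sum_{k\geqslant0}2^{-a_1k}\cos(2^kx_1),\qquad
F=\delta\Big(\frac{\delta}{2\rho_*}\sum_{k\geqslant0}2^{-\sigma k}
-\sum_{k\geqslant0}2^{-a_2k}\cos(2^kx_1)\Big)e_1 .
\]
These lacunary series belong to $C^{a_1}$ and $C^{a_2}$. We look for rigid
translations
\[
\rho=\rho_0(x_1-X(t)),\qquad u=X'(t)e_1 .
\]
The mass equation holds and the viscous term vanishes. The momentum equation reduces
to $\partial_1p=\rho\,(F_1-X'')$. It has a periodic solution $p$ exactly when the
right-hand side has zero mean, that is, when
\begin{equation}\label{ode}
\rho_*X''=\mathcal F(X):=\frac{\delta^2}2\sum_{k\geqslant0}2^{-\sigma k}
\big(1-\cos(2^kX)\big).
\end{equation}
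Multiplying \eqref{ode} by $X'$ gives the energy equality.

The function $\mathcal F$ is continuous, bounded and non-negative, and
$\mathcal F(0)=0$. So $X=0$ is a solution. For $0<X\leqslant1$, keeping one term with
$1\leqslant2^kX\leqslant2$ shows that $\mathcal F(X)\geqslant cX^\sigma$ with $c>0$.
Put $\mathcal V(X)=\int_0^X\mathcal F$. Since $\sigma<1$, the function
$\mathcal V^{-1/2}$ is integrable near $0^+$. Hence the relation
\[
t-t_*=\int_0^{X(t)}\Big(\frac{\rho_*}{2\mathcal V(\eta)}\Big)^{1/2}d\eta
\quad\text{for }t\geqslant t_*,\qquad X(t)=0\quad\text{for }t\leqslant t_*,
\]
defines, for each $t_*\geqslant0$, a nonzero $C^2$ solution of \eqref{ode} with
$X(0)=X'(0)=0$. Different values of $t_*$ give different solutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGZ} H.~Abidi, G.~Gui and P.~Zhang, \emph{Global well-posedness of 2-D
incompressible anisotropic Navier--Stokes equations with variable density},
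arXiv:2603.16409.

\bibitem{AZ} H.~Abidi and P.~Zhang, \emph{On the global well-posedness of 2-D
inhomogeneous incompressible Navier--Stokes system with variable viscous coefficient},
J. Differential Equations 259 (2015).

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo, \emph{Non-uniqueness of Leray
solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022).

\bibitem{AC} D.~Albritton and M.~Colombo, \emph{Non-uniqueness of Leray solutions to the
hypodissipative Navier--Stokes equations in two dimensions}, Comm. Math. Phys. 402 (2023).

\bibitem{AKM} S.~N.~Antontsev, A.~V.~Kazhikhov and V.~N.~Monakhov, \emph{Boundary value
problems in mechanics of nonhomogeneous fluids}, North-Holland, 1990.

\bibitem{BF} F.~Boyer and P.~Fabrie, \emph{Mathematical tools for the study of the
incompressible Navier--Stokes equations and related models}, Springer, 2013.

\bibitem{CP} M.~P.~Coiculescu and S.~Palasek, \emph{Non-uniqueness of smooth solutions of
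the Navier--Stokes equations from critical data}, preprint, 2025.

\bibitem{DM} R.~Danchin and P.~B.~Mucha, \emph{The incompressible Navier--Stokes
equations in vacuum}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{Desjardins} B.~Desjardins, \emph{Regularity results for two-dimensional flows of
multiphase viscous fluids}, Arch. Rational Mech. Anal. 137 (1997).

\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{Ordinary differential equations,
transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{GG} F.~Gancedo and E.~Garc\'ia-Ju\'arez, \emph{Global regularity of 2D
Navier--Stokes free boundary with small viscosity contrast}, Ann. Inst. H. Poincar\'e C
Anal. Non Lin\'eaire 40 (2023).

\bibitem{HSWZ} T.~Hao, F.~Shao, D.~Wei and Z.~Zhang, \emph{Global well-posedness of
inhomogeneous Navier--Stokes equations with bounded density}, preprint, 2024.

\bibitem{HLL} C.~He, J.~Li and B.~L\"u, \emph{Global well-posedness and exponential
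stability of 3D Navier--Stokes equations with density-dependent viscosity and vacuum in
unbounded domains}, Arch. Ration. Mech. Anal. 239 (2021).

\bibitem{HWY} T.~Hou, Y.~Wang and C.~Yang, \emph{Nonuniqueness of Leray--Hopf solutions
to the unforced incompressible 3D Navier--Stokes equation}, preprint, 2025.

\bibitem{LZ} X.~Liao and R.~Zimmermann, \emph{Global-in-time well-posedness for the
two-dimensional incompressible Navier--Stokes equations with freely transported viscosity
coefficient}, preprint, 2024.

\bibitem{LionsProdi} J.-L.~Lions and G.~Prodi, \emph{Un th\'eor\`eme d'existence et
unicit\'e dans les \'equations de Navier--Stokes en dimension 2}, C. R. Acad. Sci. Paris
248 (1959).

\bibitem{Lions} P.-L.~Lions, \emph{Mathematical topics in fluid mechanics. Vol.~1:
Incompressible models}, Oxford University Press, 1996.

\bibitem{PZ} M.~Paicu and P.~Zhang, \emph{Striated regularity of 2-D inhomogeneous
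incompressible Navier--Stokes system with variable viscosity}, Comm. Math. Phys. 376
(2020).

\bibitem{PengWang} Y.~Peng and H.~Wang, \emph{On regularity and stability results of
global weak solutions to two-dimensional Navier--Stokes equations with density-dependent
viscosity and vacuum}, arXiv:2611.12759.

\bibitem{Simon} J.~Simon, \emph{Nonhomogeneous viscous incompressible fluids: existence of
velocity, density, and pressure}, SIAM J. Math. Anal. 21 (1990).

\bibitem{Sohr} H.~Sohr, \emph{The Navier--Stokes equations. An elementary functional
analytic approach}, Birkh\"auser, 2001.

\bibitem{Vishik} M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for
the Euler equations of an ideal incompressible fluid, I and II}, arXiv:1805.09426 and
arXiv:1805.09440.

\bibitem{Wang} H.~Wang, \emph{Global existence and uniqueness of Lions' weak solutions for
the 2D inhomogeneous Navier--Stokes equations in bounded domains}, arXiv:2610.41637.

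\bibitem{Yih} C.-S.~Yih, \emph{Instability due to viscosity stratification}, J. Fluid
Mech. 27 (1967).

\bibitem{Zodji} M.~Zodji, \emph{Global-in-time discontinuous solutions for the two-phase
model of compressible fluids with density-dependent viscosity}, arXiv preprint, October
2025.

\end{thebibliography}
\end{document}
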